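# Exact phase boundary of the dissipative quantum Sherrington–Kirkpatrick model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine rigorously, at every positive temperature, the glass transition of the Sherrington–Kirkpatrick model in a transverse field coupled to an Ohmic bath. The system is paramagnetic if and only if $J\chi\le 1$, where $\chi$ is the susceptibility of the smallest solution of a self-consistent single-spin problem. We obtain the free energy of the whole paramagnetic phase and prove that the transition is continuous. The critical field increases strictly with the friction, and we compute its strong-friction asymptotics. The boundary had not been established even for the isolated model, which is included.

## 1 Introduction

An Ohmic environment slows the tunnelling of a two-level system [1]. In a quantum spin glass, tunnelling melts the glass, so the environment should move the transition. Cugliandolo, Grempel, Lozano and Lozza [2] examined this question for Ising $p$-spin models in a transverse field $\Gamma$, following work on the spherical model [3]. They used replicas, a one-step Ansatz and an extrapolation from 8–13 time slices. For the frictions they sampled, they found that the bath enlarges the glass and that the transition for $p=2$ is continuous.

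For $p=2$, the Sherrington–Kirkpatrick (SK) case, the location of the transition has remained unproved even without a bath. Replica theory places it where the local susceptibility reaches $1/J$. This criterion is due to Bray and Moore [4] and underlies later estimates [5]. Being a local instability condition, it neither identifies the physical solution of the self-consistency equation nor excludes an earlier first-order transition.

The available rigorous results concern the isolated model. It is paramagnetic for $T>J$ [6] and glassy for small $T$ and $\Gamma$ [7], and its free energy obeys a Parisi formula [8]. The closest work is by Manai and Warzel. They found the boundary of a modified, "self-overlap-corrected" model [9], and proved that the true model is paramagnetic for $\Gamma>4J\tanh\beta\Gamma$ [10]. They leave the true boundary open. Two obstacles are that the annealed free energy is wrong in the low-temperature paramagnet [6,10], and that time-translation invariance of the self-overlap was not known [9].

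We overcome these obstacles without replica analytic continuation or numerics. Reflection positivity, applied to weak probes on a few spins, yields a dominant self-overlap that is translation invariant and obeys a stability bound. Guerra's interpolation then bounds the free energy by a single-spin maximization, which we solve with a correlation inequality.

We find that the Bray–Moore criterion is exact when applied to the smallest self-consistent solution. The enlargement of the glass and the continuity of the transition, seen numerically in [2] for $p=2$, follow for all frictions and all $T>0$.

Section 2 defines the model and the single-spin problem. Section 3 states and proves the results, and Section 4 concludes.

## 2 The model

We set $\hbar=k_B=1$ and $\beta=1/T$, and consider

$$H=-\sum_{i<j}W_{ij}\hat\sigma^z_i\hat\sigma^z_j-\Gamma\sum_i\hat\sigma_i^x+\sum_{i,l}\Big[\frac{\hat p_{il}^2}{2m_l}+\frac{m_l\Omega_l^2}{2}\Big(\hat x_{il}-\frac{c_l\hat\sigma^z_i}{m_l\Omega_l^2}\Big)^2\Big].$$

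The $W_{ij}$ are independent centred Gaussians of variance $J^2/N$. The spectral density is Ohmic,

$$I(\omega)=\frac\pi2\sum_l\frac{c_l^2}{m_l\Omega_l}\delta(\omega-\Omega_l)=2\eta\,\omega\,\Theta(\omega_c-\omega).$$

Throughout, $T,\Gamma,J>0$ and $\eta\ge0$.

Spin histories are paths $\sigma_i(t)=\pm1$ on a circle of length $\beta$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2$ product and norm in one or two times. An even function $K(\tau)$ is identified with the kernel $K(t-s)$, and $\int K$ means $\int_0^\beta K(\tau)d\tau$. Constants $C$ do not depend on $N$.

Let $\mu_0$ be the path measure of a free spin, with weight $\Gamma\,dt$ per flip. Tracing out the oscillators gives, up to the free bath factor and a constant energy shift,

$$Z_N=\int\prod_i\mu(d\sigma_i)\,e^{X(\sigma)},\qquad X=\frac12\int_0^\beta\sigma(t)\cdot W\sigma(t)\,dt,\qquad \mu(d\sigma_i)=e^{\frac12(\sigma_i,k\sigma_i)}\mu_0(d\sigma_i),$$

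where

$$k(\tau)=\frac1\pi\int_0^\infty I(\omega)\frac{\cosh\omega(\beta/2-\tau)}{\sinh(\beta\omega/2)}\,d\omega,\qquad \kappa\equiv\int k=\frac{4\eta\omega_c}{\pi}.$$

We give $W$ independent Gaussian diagonal entries of variance $2J^2/N$, so that it is a GOE matrix. This changes neither the Gibbs average $\langle\cdot\rangle$ nor the pressure $P_N=N^{-1}\mathbb E\ln Z_N$.

The self-overlap and the overlap of two independent copies are

$$Q_\sigma(t,s)=\frac{\sigma(t)\cdot\sigma(s)}N,\qquad R(t,s)=\frac{\sigma(t)\cdot\sigma'(s)}N .$$

Since $\mathbb E X(\sigma)X(\sigma')=NJ^2\|R\|^2/2$, Gaussian integration by parts gives

$$\partial_JP_N=\tfrac J2\,\mathbb E\langle\|Q_\sigma\|^2-\|R\|^2\rangle .\tag{1}$$

The glass order parameter is

$$r_N=\frac1{N^2}\sum_{i,j}\mathbb E\langle\hat\sigma^z_i\hat\sigma^z_j\rangle^2=\beta^{-2}\,\mathbb E\langle\|R\|^2\rangle .$$

Two standard facts are used repeatedly.

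*Concentration.* The probability that $\ln Z_N$ deviates from its mean by more than $t$ is at most $2e^{-t^2/CN}$. The same holds if the integral is restricted to a fixed set of paths.

*Compactness.* Let $\mathcal N$ be the total number of flips. Dropping the diagonal of $W$ and bounding $Z_N$ below by Jensen's inequality gives

$$\mathbb E\langle e^{\mathcal N}\rangle\le e^{CN}.\tag{2}$$

By the Kolmogorov–Riesz criterion, the overlaps of configurations with $\mathcal N\le LN$ lie in a compact subset of $L^2$ that does not depend on $N$. The laws of $Q_\sigma$ under $\mathbb E\langle\cdot\rangle$ are therefore tight. Equations (1) and (2) and the boundedness of $k$ also make $P_N$ equicontinuous in the parameters. When $\beta$ varies, we rescale time to the unit circle.

### *Paramagnetic solution*

For one spin in a static field $h$, define

$$\Lambda(K,h)=\ln\int\mu(d\sigma)\exp\Big[\tfrac12(\sigma,K\sigma)+h\!\int\!\sigma\Big].$$

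Let $m_{K,h}$ be its magnetization, $C_{K,h}$ its connected two-time correlation, and $F_K=C_{K,0}$. The self-consistency equation of [2,4] is

$$G=F_{J^2G}.\tag{3}$$

For $K\ge0$ the single-spin measure is a Trotter limit of Ising ferromagnets. By Griffiths' inequalities [11], $F_K$ increases with $K$ and $\eta$, decreases with $\Gamma$, and is at least the strictly positive free correlation. Hence the iteration $G_0=0$, $G_{j+1}=F_{J^2G_j}$ increases to the **smallest nonnegative solution** $G_*$ of (3). We put

$$\chi=\int G_*,\qquad P_*=\Lambda(J^2G_*,0)-\frac{J^2}4\|G_*\|^2 .\tag{4}$$

### *Spin-glass trial functional*

Competing states will be controlled by

$$\Psi(q,G)=\mathbb E_\xi\,\Lambda(J^2G,J\sqrt q\,\xi)-\frac{J^2}4\|G\|^2-\frac{\beta Jq}2,\tag{5}$$

where $\xi$ is a standard Gaussian. Its domain $\mathcal D$ consists of constants $q\ge0$ and even functions $G\in L^2$ with $G\ge0$ and $\int G\le1/J$.

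## 3 Results

**Theorem.**

**(a)** If $J\chi\le1$, then $P_N\to P_*$ and $r_N\to0$.

**(b)** If $J\chi>1$, then $\liminf_N r_N>0$.

**(c)** The transition is continuous. As the parameters approach a point with $J\chi=1$, $\limsup_Nr_N$ tends to zero and the exchange energy per spin tends to its paramagnetic value.

**(d)** There is no glass for $T\ge J$. For $T<J$ the glass is exactly the region $\Gamma<\Gamma_c(T,\eta)$, where $\Gamma_c$ is the unique solution of $J\chi=1$. The function $\Gamma_c$ is continuous and strictly increasing in $\eta$. It satisfies

$$J\le\Gamma_c\coth\beta\Gamma_c\le2J+\kappa,\tag{6}$$

$$\Gamma_c\sim\frac{4\eta\omega_c}{\pi}\sqrt{1-T/J}\qquad(\eta\to\infty).\tag{7}$$

### 3.1 Method

The first tool is an inequality of Simon–Lieb type for connected correlations in a field. Its proof combines two standard random-current arguments [12]; related inequalities appear in [13].

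**Lemma 1.** For integrable even $K\ge K'\ge0$ and any static $h$,

$$0\le C_{K,h}\le F_{K'}+F_{K'}*(K-K')*C_{K,h}.\tag{8}$$

*Proof.* By symmetry take $h\ge0$. Positivity is Griffiths' inequality. For the upper bound it suffices to treat a finite ferromagnet with total couplings $K_{uv}\ge K'_{uv}\ge0$, because the Trotter limit then follows by dominated convergence.

We use the switching lemma [12]. Let $n_1$ be a current on a graph and $n_2$ a current on a subgraph. Consider the weighted sum of any function of $n_1+n_2$, restricted to the event that $n_1+n_2$ connects $x$ and $y$ within the subgraph. This sum is unchanged when $\{x,y\}$ is added modulo two to both source sets.

First let $h=0$. Split each bond into a blue edge of strength $K'_{uv}$ and a red edge of strength $K_{uv}-K'_{uv}$. Let $n_1$ live on all edges and $n_2$ on blue edges, with partition sums $Z,Z'$ and correlations $F,F'$. Switching gives

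$$ZZ'(F_{ab}-F'_{ab})=\sum_{\partial n_1=\{a,b\},\ \partial n_2=\emptyset}w(n_1)w(n_2)\,\mathbf 1[a\not\leftrightarrow b\text{ in blue}].$$

The blue cluster of $a$ contains exactly one source of $n_1$, so some red edge $uv$ leaving it carries current. The indicator is thus at most $\sum_{u,v}n_1^{\rm red}(uv)\,\mathbf 1[a\leftrightarrow u\text{ in blue}]$. Removing one unit of red current produces the factor $K_{uv}-K'_{uv}$ and adds the sources $u,v$ to $n_1$. Switching $\{a,u\}$ then yields

$$F_{ab}\le F'_{ab}+\sum_{u,v}F'_{au}(K-K')_{uv}F_{vb}.\tag{9}$$

For $h>0$, represent the field by a ghost vertex and let both currents have couplings $K$. Switching shows that $Z^2C_{ab}$ is the sum over $\partial n_1=\{a,b\}$, $\partial n_2=\emptyset$ with $a,b$ not connected to the ghost. Condition on the set $S$ of sites not connected to the ghost. The currents inside $S$ are unconstrained, so

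$$C_{ab}=\sum_S\pi(S)F^S_{ab}.$$

Here $\pi$ is the law of $S$ for two sourceless currents. The function $F^S$ is the zero-field correlation of the system restricted to $S$, set to zero unless $a,b\in S$. Apply (9) inside $S$, use $F'^S\le F'$, and average over $S$. ∎

This inequality solves the maximization of (5).

**Lemma 2.** If $J\chi\le1$, the unique maximizer of $\Psi$ on $\mathcal D$ is $(0,G_*)$. In particular $\max\Psi=P_*$.

*Proof.* On $\mathcal D$ we have $\Lambda(J^2G,h)\le C+\beta|h|$, so $\Psi\to-\infty$ as $q+\|G\|\to\infty$. The first term of (5) is weakly continuous in $G$ by dominated convergence, and the second is weakly upper semicontinuous. A maximizer $(q,G)$ therefore exists.

Let $\bar C$ and $\overline{m^2}$ be the $\xi$-averages of $C_{K,h}$ and $m_{K,h}^2$ at this maximizer. Since $\partial_q\Psi=\frac{\beta J}2(J\int\bar C-1)$, we have $\int\bar C\le1/J$, with equality if $q>0$. So $\bar C-G$ is an admissible direction, and the derivative of $\Psi$ along it is

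$$\frac{J^2}2\Big[\|\bar C-G\|^2+\beta\,\overline{m^2}\Big(\int\bar C-\int G\Big)\Big]\le0 .$$

The second term is nonnegative if $q>0$ and zero if $q=0$. Hence $G=\bar C$. In particular $G$ is continuous and $G(0)=1-\overline{m^2}$.

Put $\Delta=(G-G_*)_+$. Apply (8) with $K=J^2G$ and $K'=J^2\min(G,G_*)$, for which $F_{K'}\le G_*$. Averaging over $\xi$ gives

$$\Delta\le J^2\,G_**\Delta*G .$$

The right side has integral $J^2\chi\int G\int\Delta\le\int\Delta$, so equality holds everywhere. But $\Delta(0)=0$, while the right side is at least $J^2(\min G_*)\int\Delta\int G$. As $\Delta\le G$, this forces $\Delta=0$. Thus $G\le G_*$.

If $q>0$, then $\int G=1/J\ge\chi$ gives $G=G_*$ and hence $\overline{m^2}=0$. This is impossible, since $\Lambda$ is even and strictly convex in $h$. So $q=0$ and $G$ solves (3). By minimality $G=G_*$. ∎

The second tool is reflection positivity (RP) [14]. Let $\theta$ be the reflection $t\to-t$. A measure is RP if $\langle A\,\theta A\rangle\ge0$ for every real $A$ depending only on times in $[0,\beta/2]$. RP is preserved by products of measures and by weights $\exp(A+\theta A+\sum B\,\theta B)$, where the sum may be a positive integral.

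The measure $\mu_0$ is RP by the Markov property, and $X$ has the form $A+\theta A$. The kernel $\cosh\omega(\beta/2-t-s)$ is a sum of two products $\phi(t)\phi(s)$. Hence the bath weight preserves RP, and the Gaussian process with covariance $\cosh\omega(\beta/2-\tau)$ is RP. In particular, the Gibbs measure is RP for every $W$.

**Lemma 3.** In a time-translation-invariant RP measure, let $b(u)$ be a fixed function of the fields at time $u$, continuous in mean square. Put $c(u)=\langle(b(u)-b(0))^2\rangle$. Then $c(u)\le u\lim_{\delta\downarrow0}c(\delta)/\delta$ on $[0,\beta]$.

*Proof.* RP applied to $b(u)-b(v)$ gives $2c(u+v)\ge c(2u)+c(2v)$ for $u,v\in[0,\beta/2]$. Thus $c$ is concave, and $c(0)=0$. ∎

### 3.2 A stability bound for the self-overlap

The next statement holds in both phases and assumes nothing about replica symmetry. The bound $\int G\le1/J$ plays the role of Plefka's condition [15].

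**Proposition.** Suppose that the law of $Q_\sigma$ under $\mathbb E\langle\cdot\rangle$ converges to $\mathcal L$ along a sequence of sizes. Then the support of $\mathcal L$ contains a translation-invariant kernel $Q$ such that:

1. $Q=q+G$ with $(q,G)\in\mathcal D$, and $\int G=1/J$ if $q>0$;
2. $\|Q\|^2\ge\lim\mathbb E\langle\|Q_\sigma\|^2\rangle$;
3. $q=0$ if $r_N\to0$ along the sequence.

*Proof.* **Step 1: a weak perturbation.** Let $n=n_N\le\ln N$ tend to infinity so slowly that

$$e^n\,\mathbb E\langle\min(1,\operatorname{dist}(Q_\sigma,\operatorname{supp}\mathcal L))\rangle\to0 .$$

If $r_N\to0$, require also $e^nr_N\to0$. For integers $l\ge0$, put

$$D_l(\tau)=\frac{\cosh l(\frac12-\tau/\beta)}{\cosh(l/2)},\qquad \epsilon_l=2^{-l}n^{-1/4}.$$

Let $\langle\cdot\rangle_V$ be the Gibbs measure tilted by $e^V$, where

$$V=\frac12\sum_{i\le n}\sum_{l\ge0}\epsilon_l(\sigma_i,D_l\sigma_i)+n^{7/8}\|Q_\sigma\|^2 .$$

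This measure is translation invariant. It is also RP, because $\|Q_\sigma\|^2=N^{-2}\sum_{ij}(A_{ij}+\theta A_{ij})^2$ with $A_{ij}=\int_0^{\beta/2}\sigma_i\sigma_j$.

Its density with respect to $\langle\cdot\rangle$ is at most $e^{Cn^{7/8}}$. So (2) persists, as does $r_N\to0$ when assumed. Along a subsequence, the law of $Q_\sigma$ under $\mathbb E\langle\cdot\rangle_V$ converges to a law $\mathcal L'$ carried by $\operatorname{supp}\mathcal L$. Dividing $\langle V\rangle_V\ge\langle V\rangle$ by $n^{7/8}$ gives

$$\int\|Q\|^2d\mathcal L'\ge\int\|Q\|^2d\mathcal L .$$

It therefore suffices to prove invariance and items 1 and 3 for $\mathcal L'$-almost every $Q$.

**Step 2: translation invariance.** Fix $l,l'$. Represent the corresponding terms of $V$ by Gaussian probes $x_i^l$, $i\le n$, with covariance $D_l$ and coupling $\sqrt{\epsilon_l}\,(x_i^l,\sigma_i)$. The joint measure is RP. Given $\sigma$, distinct probes are independent Gaussians with means $\sqrt{\epsilon_l}\,D_l*\sigma_i$ and covariances $D_l$.

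Take $b(u)=n^{-1}\sum_{i\le n}x_i^l(u)x_i^{l'}(u)$. Its conditional mean is a constant plus $\sqrt{\epsilon_l\epsilon_{l'}}\,B(u)$, where

$$B(u)=\iint D_l(u-t)D_{l'}(u-s)\,Q^{(n)}(t,s)\,dt\,ds$$

and $Q^{(n)}$ is the self-overlap of the first $n$ spins. The function $B$ is uniformly Lipschitz. The conditional variance of $b(\delta)-b(0)$ is at most $C\delta/n$, since $1-D_l(\delta)\le C\delta$. Thus $c(\delta)\le C\delta/n+C\delta^2$, and Lemma 3 gives $c(u)\le C/n$. Consequently

$$\langle(B(u)-B(0))^2\rangle_V\le\frac{C}{n\epsilon_l\epsilon_{l'}}=O(n^{-1/2}).$$

The sites are exchangeable under $\mathbb E\langle\cdot\rangle$. By Hoeffding's inequality for sampling without replacement, replacing $Q^{(n)}$ by $Q_\sigma$ changes $B(u)$ by more than $\delta$ with probability at most $2e^{-\delta^2n/C}$. This still tends to zero after multiplication by $e^{Cn^{7/8}}$. So for $\mathcal L'$-almost every $Q$, the function $B$ built from $Q$ is constant for all $l,l'$.

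The $D_l$ span the polynomials in $\cosh(\frac12-\tau/\beta)$, which are dense among even continuous functions on the circle. We may therefore replace $D_l,D_{l'}$ by $\cos\omega_a\tau,\cos\omega_b\tau$, where $\omega_j=2\pi j/\beta$. The Fourier coefficients of $Q$ then satisfy

$$\sum_{j=\pm a,\ j'=\pm b}Q_{jj'}\,e^{i\omega_{j+j'}u}=\text{const}.$$

Each nonzero value of $j+j'$ comes from a single pair $(j,j')$. Hence $Q_{jj'}=0$ unless $j+j'=0$, which means $Q=Q(t-s)$.

**Step 3: the overlap is static.** Let $e_j$ be the normalized function proportional to $\cos\omega_jt$, and put $v=\int e_j(t)\sigma(t)dt\in\mathbb R^N$. Apply Lemma 3 to $b(u)=y\cdot\sigma(u)/N$ with fixed $y\in\{\pm1\}^N$. A flip changes $b$ by $\pm2/N$, so $c(u)\le4u\langle\mathcal N\rangle_V/\beta N^2$.

Take $y=\sigma'(s)$ from an independent copy. For $j\ge1$ we have $\int e_j=0$, so (2) gives

$$\mathbb E\langle\|v\cdot\sigma'/N\|^2\rangle_V\to0.\tag{10}$$

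If $r_N\to0$, then (10) also holds for $j=0$.

**Step 4: a resolvent identity.** Let $\Pi=(z-W)^{-1}$, and let $\nu_j$ be the positive measure with Stieltjes transform $\hat\nu_j(z)=v\cdot\Pi v/N$. Introduce also the $2\times2$ matrix kernel

$$M_{ab}(t,s)=\sigma(t)\cdot W^{a+b}\sigma(s)/N,\qquad a,b\in\{0,1\}.$$

The operator norm of $W$ tends to $2J$. Moreover $N^{-1}\operatorname{tr}\Pi$ tends to the semicircle transform $s(z)$, which obeys $z-J^2s=1/s$. Pass to a subsequence along which $Q_\sigma$, $M$ and all the $\nu_j$ converge jointly in law, using the weak $L^2$ topology for $M$. In the limit, let $\bar M$ and $\bar\nu_j$ be the conditional expectations given $Q$.

Let $f=f(Q_\sigma)$ be bounded and continuous, and let $z$ be nonreal. Put $S=\int\sigma(t)\sigma(t)^{\mathsf T}dt$, and let $S'$ be the same matrix for an independent copy. Integration by parts in $W$ gives

$$\frac1N\mathbb E\langle f\,v\cdot W\Pi v\rangle_V=\frac{J^2}{N^2}\mathbb E\big\langle f\,[\,v\cdot\Pi^2v+(\operatorname{tr}\Pi)\,v\cdot\Pi v+v\cdot(S-S')\Pi v\,]\big\rangle_V .$$

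On the left, $v\cdot W\Pi v/N=z\hat\nu_j-g_j$ with $g_j=(e_j,Q_\sigma e_j)$. On the right, the first term is $O(1/N)$, and the $S'$ term vanishes in the limit whenever (10) holds. Step 2 gives $Q_\sigma e_j-g_je_j\to0$, so

$$\frac{v\cdot S\Pi v}{N^2}=\int(Q_\sigma e_j)(t)\,\frac{\sigma(t)\cdot\Pi v}{N}\,dt=g_j\hat\nu_j+o(1).$$

Since $f$ is arbitrary, almost surely

$$\big(1-J^2g_js(z)\big)\int\frac{\bar\nu_j(d\lambda)}{z-\lambda}=g_js(z).\tag{11}$$

The identity extends analytically to all $z\notin[-2J,2J]$. On $z>2J$ the function $s$ takes every value in $(0,1/J)$. If $Jg_j>1$, the left side of (11) would vanish at a point where the right side does not. Hence $Jg_j\le1$. In particular,

$$r_N\to0\quad\Longrightarrow\quad\int Q=g_0\le1/J.\tag{12}$$

The joint law of $(Q,M)$ is translation invariant, and $Q$ itself is invariant. Hence $\bar M=\bar M(t-s)$, and it is even. Expanding (11) in $1/z$ shows that for $j\ge1$ its Fourier coefficient $\int\bar M(\tau)\cos\omega_j\tau\,d\tau$ equals

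$$\mathcal M(g_j),\qquad \mathcal M(g)=\begin{pmatrix}g&J^2g^2\\J^2g^2&J^2g+J^4g^3\end{pmatrix}.\tag{13}$$

**Step 5: continuation to zero frequency.** Take $\alpha\in\mathbb R^2$, a smooth $\phi$ supported in $(0,\beta/2)$, and an $f$ depending only on the restriction of $Q_\sigma$ to $[0,\beta/2]^2$. Apply RP to $f\cdot(\phi,\alpha_0\sigma_i+\alpha_1(W\sigma)_i)$ and sum over $i$. In the limit $\theta f=f$, and the restriction determines the invariant kernel $Q$. Therefore, almost surely,

$$\iint\phi(t)\phi(s)\;\alpha\cdot\bar M(t+s)\alpha\;dt\,ds\ge0\quad\text{for all }\alpha,\phi .$$

Replacing $\phi$ by $\phi'$ shows that the bounded function $\alpha\cdot\bar M\alpha$ is convex, hence has a continuous version on $(0,\beta)$. Widder's theorem [16] states that a continuous function of $t+s$ that is a positive semidefinite kernel is the two-sided Laplace transform of a positive measure. With the symmetry $\tau\to\beta-\tau$, this gives

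$$\alpha\cdot\bar M(\tau)\alpha=\int_{[0,\infty)}\frac{\cosh\omega(\beta/2-\tau)}{\cosh(\beta\omega/2)}\,\rho_\alpha(d\omega)\tag{14}$$

with $\rho_\alpha$ finite and positive. For $j\ge1$, the Fourier coefficients of (14) are the values at $\zeta=\omega_j$ of

$$\int_{(0,\infty)}\frac{2\omega\tanh(\beta\omega/2)}{\omega^2+\zeta^2}\,\rho_\alpha(d\omega).\tag{15}$$

This function is analytic for $\operatorname{Re}\zeta>0$. It is bounded for $\operatorname{Re}\zeta\ge1$, because $|\omega^2+\zeta^2|\ge\omega\operatorname{Re}\zeta$. For $\alpha=(1,0)$, which corresponds to $Q$ itself, call it $g(\zeta)$ and write $\rho$ for the measure.

A bounded analytic function in a half-plane that vanishes on an infinite arithmetic progression is zero. So by (13), the function (15) equals $\alpha\cdot\mathcal M(g(\zeta))\alpha$. It is nonincreasing for real $\zeta>0$, and $g'(\zeta)<0$ unless $g\equiv0$. Hence $\mathcal M'(g(\zeta))$ is positive semidefinite. Since

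$$\det\mathcal M'(g)=J^2(1-J^2g^2),$$

we obtain $g(\zeta)\le1/J$ for all $\zeta>0$.

By (14), $Q-\rho(\{0\})$ is a nonnegative function. Its integral is $g(0^+)\le1/J$. Put

$$q=\beta^{-1}\Big(\int Q-\frac1J\Big)_+\le\rho(\{0\}),\qquad G=Q-q .$$

This proves item 1, and (12) proves item 3. ∎

### 3.3 Static phases

**Upper bound on the pressure.** Take a sequence along which $P_N$ and the law of $Q_\sigma$ converge. Let $Q=q+G$ be given by the Proposition. The event $U=\{\|Q_\sigma-Q\|<\delta\}$ has averaged Gibbs probability bounded below. By concentration, restricting $Z_N$ to $U$ changes $P_N$ by $o(1)$.

We apply Guerra's interpolation at constrained self-overlap [17]. Let $\varphi(t)$ be the pressure on $U$ when $X$ is replaced by

$$\sqrt t\,X+\sqrt{1-t}\,J\sqrt q\sum_i\xi_i\!\int\!\sigma_i+(1-t)\frac{NJ^2}2(G,Q_\sigma),$$

with independent standard Gaussians $\xi_i$. Regarding $q$ as a constant kernel, we find

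$$\varphi'(t)=\frac{J^2}4\mathbb E\big\langle\|Q_\sigma-Q\|^2-\|R-q\|^2\big\rangle_t-\frac{J^2}4\big(\|Q\|^2-\|q\|^2\big).$$

Item 1 gives $\|Q\|^2-\|q\|^2=\|G\|^2+2\beta q/J$. Removing the restriction at $t=0$ gives $\varphi(0)\le\mathbb E_\xi\Lambda(J^2G,J\sqrt q\,\xi)$. Letting $\delta\to0$, we obtain for all parameter values

$$\lim P_N\le\Psi(q,G).\tag{16}$$

If $J\chi\le1$, Lemma 2 now gives $\limsup P_N\le P_*$.

**Lower bound on the pressure.** We use a second moment conditioned on the self-overlap, as was done in [9] for the free-spin measure. Suppose first that $J\chi<1$, and choose $\epsilon>0$ with $J^2\chi(\chi+\epsilon)\le1$.

Let $\mu_*$ be the normalized single-spin measure with $K=J^2G_*$ and $h=0$. Griffiths' inequality and the GHS inequality [11] give, for any field $h(t)$,

$$\ln\int e^{(h,\sigma)}d\mu_*\le\ln\int e^{(|h|,\sigma)}d\mu_*\le\tfrac12(|h|,G_*|h|)\le\tfrac\chi2\|h\|^2 .\tag{17}$$

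Let $\mathcal A=\{\|Q_\sigma-G_*\|\le\epsilon,\ \mathcal N\le LN\}$ with $L$ large. Using $\|Q_\sigma\|^2\ge2(G_*,Q_\sigma)-\|G_*\|^2$, we have

$$Z_N\ge e^{NP_*}Y,\qquad Y=\int_{\mathcal A}e^{X-NJ^2\|Q_\sigma\|^2/4}\,d\mu_*^{\otimes N}.$$

The law of large numbers gives $\mathbb EY\to1$. The second moment is the integral of $e^{NJ^2\|R\|^2/2}$ over $\mathcal A\times\mathcal A$. Choose a finite $\delta$-net $\{R_a\}$ of the possible overlaps, independent of $N$. Then

$$\|R\|^2\le\max_a\big[2(R_a,R)-\|R_a\|^2\big]+\delta^2 .$$

For $\sigma'\in\mathcal A$, the operator norm of $Q_{\sigma'}$ is at most $\chi+\epsilon$. By (17),

$$\ln\int e^{NJ^2(R_a,R)}d\mu_*^{\otimes N}(\sigma)\le\frac{J^4\chi}2\sum_i\|R_a\sigma_i'\|^2\le\frac{NJ^2}2\|R_a\|^2 .$$

Thus $\mathbb EY^2\le C_\delta e^{NJ^2\delta^2/2}$ for every $\delta$. By the Paley–Zygmund inequality, $Y\ge1/2$ with probability at least $e^{-o(N)}$. Concentration then gives $\liminf P_N\ge P_*$.

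If $J\chi=1$, let $J'\uparrow J$. Then $J'\chi(J')<1$, and $G_*(J')$ increases to a solution of (3) bounded by $G_*(J)$, hence to $G_*(J)$. Equicontinuity extends the bound. So $P_N\to P_*$ whenever $J\chi\le1$.

**Vanishing overlap and continuity.** Let a sequence of parameter values, indexed by $j$ and possibly constant, converge to a point with $J\chi\le1$. For each $j$, apply the Proposition along sizes realizing $\limsup_N\mathbb E\langle\|Q_\sigma\|^2\rangle$, and call the resulting pair $(q_j,G^{(j)})$.

By (16) and equicontinuity, $\liminf_j\Psi(q_j,G^{(j)})\ge P_*$, with $\Psi$ evaluated at the $j$th parameters. The pairs are therefore bounded, and every weak limit maximizes the limiting $\Psi$. Lemma 2 gives $q_j\to0$ and $G^{(j)}\to G_*$ weakly. Convergence of the values of $\Psi$ then forces $\|G^{(j)}\|\to\|G_*\|$. By item 2,

$$\limsup_j\limsup_N\mathbb E\langle\|Q_\sigma\|^2\rangle\le\|G_*\|^2 .\tag{18}$$

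For $J'<J$, put $K'=J'^2G_*(J')$. Lemma 2 gives

$$P_*(J)\ge\Psi(0,K'/J^2)=P_*(J')+\tfrac14\|K'\|^2(J'^{-2}-J^{-2}).$$

Since $P_N$ is convex in $J$, its derivative is at least any left difference quotient. Use equicontinuity and (1), and let $J'\uparrow J$. This gives

$$\liminf_j\liminf_N\mathbb E\langle\|Q_\sigma\|^2-\|R\|^2\rangle\ge\|G_*\|^2 .\tag{19}$$

Equations (18) and (19) show that $\lim_j\limsup_Nr_N=0$. They also show that the exchange energy per spin, $-TJ\partial_JP_N$, tends to $-TJ^2\|G_*\|^2/2$. This completes (a) and proves (c).

**The glass phase.** Suppose that $r_N\to0$ along some sequence, and pass to a subsequence with limit law $\mathcal L$. We show by a cavity argument that $J\chi\le1$, which proves (b).

Let $\langle\cdot\rangle_-$ be the Gibbs measure of the first $N-1$ spins. Omitting the last spin changes the overlaps by $O(1/N)$. The cavity field $h(t)=\sum_{j<N}W_{Nj}\sigma_j(t)$ is Gaussian, with covariance $J^2R$ between two copies. For a bounded observable $O$,

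$$\langle O\rangle=\frac{\mathcal U[O]}{\mathcal U[1]},\qquad \mathcal U[O]=\Big\langle\int\mu(d\sigma_N)\,O\,e^{(h,\sigma_N)}\Big\rangle_- .$$

By Jensen's inequality $\int e^{(h,\sigma_N)}d\mu\ge1$, and $\mathcal U[1]$ has bounded moments. Hence $\langle\|R\|^2\rangle_-\le\mathcal U[1]^2\langle\|R\|^2\rangle$ tends to zero in mean. The variance of $\mathcal U[O]$ over the couplings $W_{Nj}$ is at most $C\langle\|R\|\rangle_-$. So $\mathcal U[O]$ may be replaced by its mean over these couplings,

$$\Big\langle\int\mu(d\sigma_N)\,O\,e^{J^2(\sigma_N,Q_\sigma\sigma_N)/2}\Big\rangle_- .$$

Define $F_K$ in the same way for kernels that are not translation invariant. For a bounded Lipschitz $f$ and a test kernel $\psi$, choose

$$O=f(Q_\sigma)\big[(\sigma_N,\psi\sigma_N)-(\psi,F_{J^2Q_\sigma})\big].$$

The mean above vanishes, so $\mathbb E\langle O\rangle\to0$. By symmetry among the sites, $(\sigma_N,\psi\sigma_N)$ may be replaced by $(\psi,Q_\sigma)$. Therefore $Q=F_{J^2Q}$ holds $\mathcal L$-almost surely, and by continuity on all of $\operatorname{supp}\mathcal L$.

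Items 1 and 3 of the Proposition now provide a nonnegative solution $G$ of (3) with $\int G\le1/J$. Since $G_*\le G$, we get $J\chi\le1$.

### 3.4 The critical line

It remains to prove (d). Since $\chi\le\beta$, there is no glass for $T\ge J$. Let $T<J$.

**Strict monotonicity.** For fixed $K\ge0$, the quantity $\int F_K$ is real analytic and monotone in each of $\Gamma$ and $\eta$. It is smaller than $\beta$. It tends to $\beta$ as $\Gamma\to0$ or $\eta\to\infty$, where constant paths dominate. It is therefore strictly monotone. The iteration shows that $G_*$ increases with $\eta$. So for $\eta<\eta'$ and $K=J^2G_*(\eta)$,

$$\chi(\eta')\ge\int F_K\Big|_{\eta'}>\int F_K\Big|_{\eta}=\chi(\eta).$$

In the same way, $\chi$ is strictly decreasing in $\Gamma$.

**Bounds.** Griffiths' inequality gives $\chi\ge\tanh(\beta\Gamma)/\Gamma$, so $J\chi>1$ when $\Gamma\coth\beta\Gamma<J$. Next apply (8) to the spin without a bath, with $h=0$, $K'=0$ and $K=k+J^2G_j$. For $\chi_j=\int G_j$ this gives

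$$1/\chi_{j+1}\ge\Gamma\coth\beta\Gamma-\kappa-J^2\chi_j .$$

If $\Gamma\coth\beta\Gamma\ge2J+\kappa$, induction yields $J\chi\le1$.

**The value $J\chi=1$ is attained.** The parameter set $\{J\chi>1\}$ is open, because $\chi$ is an increasing limit of continuous functions. If $J\chi<1$, then (8) gives, for a small constant $\delta>0$,

$$F_{J^2(G_*+\delta)}\le G_*+J^2\delta\,\chi\,(\chi+o(1))<G_*+\delta .$$

This strict inequality persists for nearby parameters, so the iteration there stays below $G_*+\delta$. Thus $\{J\chi<1\}$ is open too. Together with strict monotonicity and the bounds, this shows that $\Gamma_c$ exists, is unique and continuous, increases strictly with $\eta$, and obeys (6).

**Strong friction.** Set $\Gamma=\gamma\kappa$ with $\gamma$ fixed, and let $\eta\to\infty$. The operator $k/\kappa$ is positive, trace class and independent of $\eta$. Its largest eigenvalue is $1$ and is simple, with constant eigenfunction. For small $|a|$, put $k_a=k+a\kappa/\beta$ and

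$$\mathcal Z(a)=\int e^{(\sigma,k_a\sigma)/2}d\mu_0,\qquad u(b)=\max_y\Big[\sqrt{\gamma^2+y^2}-\frac{y^2}{2b}\Big].$$

Explicitly, $u(b)=\frac12(b+\gamma^2/b)$ for $b\ge\gamma$, and $u(b)=\gamma$ otherwise.

The inequality $(\sigma,k_a\sigma)\ge2\kappa y\int\sigma-\beta\kappa y^2/(1+a)$ gives $\ln\mathcal Z(a)\ge\beta\kappa\,u(1+a)$. Conversely, decouple the action with a Gaussian field $\phi$ of covariance $k_a$, and bound the time-ordered exponential in norm. For any $b>1+a$,

$$\mathcal Z(a)\le2\,\mathbb E_\phi\, e^{\int\sqrt{\Gamma^2+\phi^2}}\le2e^{\beta\kappa u(b)}\,\mathbb E_\phi\, e^{\|\phi\|^2/2b\kappa}.$$

The last expectation is finite and independent of $\eta$. Hence $\ln\mathcal Z(a)/\beta\kappa\to u(1+a)$.

Adding the kernel $J^2G_*$ changes $\ln\mathcal Z$ by at most $\beta^2J^2/2$, so the limit is unchanged. By convexity in $a$, the derivatives at $a=0$ converge. This gives

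$$\chi\to2\beta u'(1)=\beta(1-\gamma^2)_+ .$$

The limit of $J\chi$ crosses $1$ at $\gamma^2=1-T/J$, which proves (7). ∎

## 4 Conclusions

At every positive temperature, the glass transition of the transverse-field SK model occurs exactly where the smallest self-consistent paramagnet reaches $J\chi=1$. No first-order transition pre-empts it. The bath strictly enlarges the glass, and at strong friction the critical field grows linearly according to (7). The proof uses only that $k$ is a bounded positive mixture of oscillator kernels, so it also covers non-Ohmic baths with finite $k(0)$, with $\kappa=\int k$ as the prefactor in (7).

For the isolated model, the theorem determines the boundary left open in [9,10]. The explicit bounds (6) alone improve the paramagnetic condition of [10] from $\Gamma>4J\tanh\beta\Gamma$ to $\Gamma\ge2J\tanh\beta\Gamma$, and give glass order for all $\Gamma<J\tanh\beta\Gamma$.

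These bounds are uniform as $T\to0$, but we have not analysed the ground state itself or the pattern of replica symmetry breaking inside the glass. The first-order and dynamic transitions reported in [2] for $p\ge3$ also remain outside our method, because the stability bound of Section 3.2 uses that the couplings form a matrix.
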